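\documentclass[letterpaper,11pt]{amsart}

\usepackage[margin=1.2in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[all]{xy}
\usepackage[colorlinks]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{thmC}{Theorem C}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{eg}[thm]{Example}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbf Z}
\newcommand{\Q}{\mathbf Q}
\newcommand{\R}{\mathbf R}
\newcommand{\CC}{\mathbf C}
\newcommand{\FF}{\mathbf F}
\newcommand{\A}{\mathbf A}
\newcommand{\DD}{\mathbf D}
\newcommand{\cO}{\mathcal O}
\newcommand{\cI}{\mathcal I}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cH}{\mathcal H}
\newcommand{\fra}{\mathfrak a}
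\newcommand{\frc}{\mathfrak c}
\newcommand{\frd}{\mathfrak d}
\newcommand{\frm}{\mathfrak m}
\newcommand{\om}{\omega}
\newcommand{\DB}{\underline{\Omega}^0}
\newcommand{\rd}[1]{\lfloor #1\rfloor}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Sing}{Sing}
\DeclareMathOperator{\adj}{adj}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\rt}{rt}

\begin{document}

\title{Spectral jets and rational singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Musta\c{t}\u{a} characterized rational singularities of local complete
intersections by their jet schemes, and Aizenbud and Avni characterized
them by counting points over $\Z/p^m$. Both criteria fail for general
varieties. We prove versions of both with no hypothesis on the
singularities. The variety is presented as a finite cover of a smooth one,
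and its jets are replaced by the eigenvalues of a single function along the
jets of the base. The dimensions of the resulting spaces detect rational
singularities, as well as Cohen--Macaulay Du Bois singularities. The proof
rests on an inversion of adjunction theorem in which the lci-defect
correction of de Fernex and Docampo is absorbed by the largest elementary
divisor of a matrix. We also obtain a jet formula for rational thresholds
and a criterion for rationality in terms of pseudospectra.
\end{abstract}

\maketitle

\section{Introduction}

This paper gives a criterion for rational singularities in terms of jets
that is valid on every variety. It is stated in Theorem~A, and it has an
arithmetic counterpart, Theorem~B. We describe these first, and then the
statement on discrepancies, Theorem~C, from which they are derived.

Let $X$ be a local complete intersection variety of dimension $n$.
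Musta\c{t}\u{a} \cite{Mus01} proved that $X$ has rational singularities if
and only if all its jet schemes $X_m$ are irreducible. Equivalently, $X_m$
has dimension $n(m+1)$ and only one component of that dimension. For normal
$X$, the dimension condition alone characterizes log canonical singularities
\cite{Mus01,EM04}.

De Fernex and Docampo \cite{dFD14} and Ishii \cite{Ish13} determined what
these conditions mean on an arbitrary variety: they express bounds on
Jacobian discrepancies. Such bounds force the embedding dimension to be at
most $2n$, so they fail already on the cone over a rational normal quartic.
It is shown in \cite{dFD14} that, on a normal Cohen--Macaulay variety,
rational and Du Bois singularities are recovered once the Jacobian
discrepancy is corrected by the inverse of the lci-defect ideal $\frd_X$.
The jet schemes do not see this correction. The question is therefore
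whether some other finite-dimensional spaces of jets do.

We show that they exist, and that they can be defined by linear algebra. Let
$X$ be a reduced affine scheme of pure dimension $n \ge 1$ with coordinate
ring $A$. Choose a finite morphism $\rho\colon X \to B$ to a smooth affine
variety of dimension $n$, for example a Noether normalization. Choose also a
function $z \in A$ that separates the points of a general fiber. An $m$-jet
$\gamma$ of $B$ determines a module $A_\gamma = \gamma^*A$ over
$\CC[t]/(t^{m+1})$, on which $z$ acts. The space of \emph{spectral $m$-jets}
is
\[
S_m := \big\{(\gamma,\zeta) \in B_m \times \CC[t]/(t^{m+1}) \;\big|\;
zv = \zeta v \text{ for some } v \in A_\gamma \smallsetminus tA_\gamma\big\}.
\]
If $(\rho,z)$ embeds $X$ as a hypersurface, then $S_m = X_m$.

We ask that $z$ be \emph{admissible} (Definition~\ref{d:adm}). This is no
restriction on $X$. Any $z$ as above becomes admissible when it is
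multiplied by its discriminant, and is already admissible if $X$ is
Cohen--Macaulay.

\begin{thmA}
Let $X$ be a reduced affine scheme of pure dimension $n \ge 1$, and fix any
$\rho$ and any admissible $z$.
\begin{enumerate}
\item[(a)]
$X$ has rational singularities if and only if, for every $m$, the set $S_m$
has dimension $n(m+1)$ and has as many irreducible components of that
dimension as $X$ has irreducible components.
\item[(b)]
$X$ is Cohen--Macaulay and has Du Bois singularities if and only if
$\dim S_m = n(m+1)$ for every $m$.
\end{enumerate}
\end{thmA}

The scheme is not assumed to be normal, Cohen--Macaulay or $\Q$-Gorenstein.
In~(a), the first two properties are consequences of the condition on $S_m$.
The same spaces compute the rational thresholds of Schwede and Takagi
\cite{ST08}. The formula, given in Corollary~\ref{c:rt}, is modeled on
Musta\c{t}\u{a}'s formula for log canonical thresholds on smooth varieties
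\cite{Mus02}.

\medskip

Aizenbud and Avni \cite{AA18} proved that a geometrically integral local
complete intersection over $\Q$ has rational singularities exactly when it
has about $p^{mn}$ points over $\Z/p^m$. To remove their hypothesis, suppose
that $X$, $\rho\colon X \to \A^n$ and an admissible $z$ are defined over
$\Q$. For almost all primes $p$, each $x \in (\Z/p^m)^n$ gives a
$\Z/p^m$-module $A_x$ on which $z$ acts. Eigenvalues are defined as above,
with $p$ in place of $t$. Let $E(p,m)$ be the number of eigenvalues of $z$ on
$A_x$, averaged over $x$.

\begin{thmB}
Let $X$ be a geometrically integral affine variety of positive dimension over
$\Q$. The following are equivalent.
\begin{enumerate}
\item[(a)] $X_\CC$ has rational singularities.
\item[(b)] There is a constant $C$ such that $|E(p,m) - 1| \le Cp^{-1/2}$ for
almost all $p$ and all $m \ge 1$.
\item[(c)] For every $m \ge 1$, we have $\lim_{p \to \infty} E(p,m) = 1$.
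\item[(d)] For almost all $p$, the sequence $E(p,m)$ is bounded in $m$.
\end{enumerate}
\end{thmB}

There is also a statement at the archimedean place. A Cohen--Macaulay scheme
has rational singularities if and only if the $\epsilon$-pseudospectra of
the matrices of $z$ have area $O(\epsilon^2)$ on average
(Theorem~\ref{t:pseudo}).

\medskip

Both theorems come from the following form of inversion of adjunction. Let
$V$ be the image of $X$ in $M = B \times \A^1$ under $\pi = (\rho,z)$. This
hypersurface is usually far more singular than $X$. Suppose that $X$ is
Cohen--Macaulay, and let $y$ be the coordinate on $\A^1$. Then $V$ is defined
by the determinant of the operator $y - z$. Let $\frc \subset \cO_M$ be the
ideal of submaximal minors of this operator. For a prime divisor $F$ over $M$
with discrepancy $k_F$, put
\[
a_F := k_F + 1 - \ord_F(V) + \ord_F(\frc).
\]

\begin{thmC}
Assume that $X$ is Cohen--Macaulay. Then $X$ has rational singularities if
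and only if $a_F > 0$ for every exceptional divisor $F$ over $M$. It has Du
Bois singularities if and only if $a_F \ge 0$ for every such $F$.
\end{thmC}

The ideal $\frc$ enters with the same sign as $\frd_X$ does in \cite{dFD14},
and in general a difference of two orders of vanishing cannot be read from
jets of a fixed order. Here it can. Along an arc, $\ord(V) - \ord(\frc)$ is
the exponent of the largest elementary divisor of $y-z$, and this exceeds $m$
precisely when the $m$-jet of the arc lies in $S_m$.

The new ingredients are the spaces $S_m$, this observation, and the fact that
$S_m$ also detects the failure of the Cohen--Macaulay property. The other
tools are known. The identification of $\frc$ with the conductor is in Mond
and Pellikaan \cite{MP89}. The first half of Theorem~C combines it with the
adjoint ideal sequence of \cite[\S9.3.E]{Laz04}. The second half uses
\cite{Sch07,KS16}, and passes through a criterion by logarithmic forms which,
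for normal varieties, is that of Kov\'acs, Schwede and Smith \cite{KSS10}.
Dimensions are computed as in \cite{ELM04} and volumes as in \cite{Den87}.

Among recent works, Bath and Musta\c{t}\u{a} \cite{BM26} use contact loci to
study determinantal hypersurfaces. In our notation this concerns $V$ rather
than $X$. Derived jet spaces \cite{DMO26} have the same points as the usual
ones. Twisted arcs on Artin stacks, which Landi \cite{Lan26} applies to
minimal log discrepancies, require $\Q$-Gorenstein singularities.

Our results have two limitations. They do not characterize Du Bois
singularities that are not Cohen--Macaulay. Moreover, spectral jets do not
compute minimal log discrepancies (Example~\ref{eg:mld}), so we obtain
nothing toward Shokurov's ascending chain conjecture for these invariants.

\medskip

Schemes are of finite type over $\CC$, except in Section~\ref{ss:arith}. The
dimension and the components of a constructible set are those of its closure.
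A reduced scheme $X$ has rational singularities if $\cO_X \to Rf_*\cO_Y$ is a
quasi-isomorphism for a resolution $f\colon Y \to X$. By duality and
Grauert--Riemenschneider vanishing, this holds for equidimensional $X$ if and
only if $X$ is Cohen--Macaulay and $f_*\om_Y = \om_X$ (Kempf's criterion, see
\cite[Theorem~5.10]{KM98}). The scheme has Du Bois singularities if the
natural map $\cO_X \to \DB_X$ of \cite{DB81} is a quasi-isomorphism.

\section{Spectral jets}
\label{s:spectral}

This section contains the definitions and the linear algebra that we need.

\subsection{Admissible functions}

Let $X$, $A$ and $\rho\colon X \to B$ be as in the introduction, and let
$P = \cO(B)$. Every component of $X$ dominates $B$, so $A$ is a torsion-free
$P$-module. Let $r$ be its rank. The scheme $X$ is Cohen--Macaulay if and
only if $A$ is locally free.

A function $z \in A$ is \emph{primitive} if it generates the \'etale algebra
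$A \otimes_P \CC(B)$. Such functions exist by the primitive element theorem.
The characteristic polynomial $\chi \in P[y]$ of a primitive $z$ is
squarefree, and $P[y]/(\chi) = P[z] \subset A$. Thus $\chi$ defines a reduced
hypersurface $V$ in $M = B \times \A^1$. The morphism
$\pi = (\rho,z)\colon X \to V$ is finite and birational, hence an isomorphism
over $V_{\rm reg}$.

\begin{defi}
\label{d:adm}
A primitive function $z$ is \emph{admissible} if $z = hz_0$ with $z_0 \in A$
and $h \in P$, where multiplication by $h$ on $A$ factors through a free
$P$-module of finite rank.
\end{defi}

If $A$ is locally free we can take $h = 1$. In general, if $z_0$ is primitive
with discriminant $h$, then $hA$ is contained in the free module $P[z_0]$. So
$hz_0$ is admissible.

From now on $z$ is admissible. We regard $S_m$ as a subset of the jet scheme
$M_m$. After choosing a presentation of $A$, membership in $S_m$ becomes a
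first-order condition on the coordinates of the jet. Hence $S_m$ is
constructible by Chevalley's theorem. We write
$\psi_m\colon M_\infty \to M_m$ for the truncation of arcs.

\subsection{The Cohen--Macaulay case}

Assume in this subsection that $A$ is locally free. The endomorphism
\[
\Phi := y - z \quad\text{of}\quad A \otimes_P P[y]
\]
has determinant $\chi$ and cokernel $\pi_*\cO_X$. Let $\frc \subset \cO_M$ be
generated by its minors of size $r-1$. This is the first Fitting ideal of
$\pi_*\cO_X$, and it contains $\chi$. The trace embeds $\pi_*\om_X$ in the
invertible sheaf $\om_V$. Part~(a) of the next lemma is essentially in
\cite{MP89}. We include the short proof.

\begin{lem}
\label{l:cond}
\begin{enumerate}
\item[(a)] We have $\pi_*\om_X = \frc\cdot\om_V$. In particular, $\frc$ is
trivial away from $\Sing V$.
\item[(b)] At a closed point of $V$, with maximal ideal $\frm \subset \cO_M$,
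we have $\chi \in \frm\frc$.
\end{enumerate}
\end{lem}

\begin{proof}
We may assume that $\Phi$ is a matrix. By duality,
$\pi_*\om_X = \Hom_{\cO_V}(A,\cO_V) \otimes \om_V$, and the trace is
evaluation at $1$. Since $\phi(a) = (a\phi)(1)$, the ideal of values $\phi(1)$
is the sum of the images of all homomorphisms $\phi\colon A \to \cO_V$.

Such a homomorphism is given by a row vector $u$ over $\cO_M$ satisfying
$u\Phi = \chi w$ for some row vector $w$. Multiplying by the adjugate matrix,
we see that this equation is equivalent to $u = w\adj(\Phi)$. The images
therefore generate $\frc\cdot\cO_V$, which proves~(a).

Near a point of $V$, the matrix $\Phi$ is equivalent to the direct sum of an
identity matrix and a square matrix $\Phi'$ of positive size with entries in
$\frm$. The ideal $\frc$ is generated by the submaximal minors of $\Phi'$.
Expanding $\det\Phi'$ along a row gives~(b).
\end{proof}

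For an arc $\alpha$ on $M$, the matrix $\alpha^*\Phi$ over $\CC[\![t]\!]$ has
a Smith normal form with diagonal entries $t^{d_1},\dots,t^{d_r}$, where
$d_1 \le \dots \le d_r \le \infty$. Put $e(\alpha) := d_r$.

\begin{lem}
\label{l:smith}
We have $\psi_m(\alpha) \in S_m$ if and only if $e(\alpha) \ge m+1$. If
$\alpha$ is not contained in $V$, then
\[
e(\alpha) = \ord_\alpha(\chi) - \ord_\alpha(\frc).
\]
In particular $S_m \subset V_m$, with equality over $V_{\rm reg}$.
\end{lem}

\begin{proof}
A diagonal matrix over $\CC[t]/(t^{m+1})$ kills a vector with a unit entry if
and only if one of its diagonal entries is zero. This gives the first
assertion. The others follow from $\ord_\alpha(\chi) = d_1 + \dots + d_r$ and
$\ord_\alpha(\frc) = d_1 + \dots + d_{r-1}$.
\end{proof}

\subsection{The failure of flatness}

When $A$ is not locally free, torsion produces many eigenvalues. Write
$z = hz_0$ as in Definition~\ref{d:adm}.

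\begin{lem}
\label{l:torsion}
Let $P \to O$ be a homomorphism to a discrete valuation ring with uniformizer
$t$, and let $A_O = A \otimes_P O$. Suppose that $h \ne 0$ in $O$ and that
$\dim A_O/tA_O > r$. Then there is $v \in A_O \smallsetminus tA_O$ such that
$zv = \zeta v = 0$ for all $\zeta \in hO$.
\end{lem}

\begin{proof}
The module $A[1/h]$ is a direct summand of a free module, so it is locally
free of rank $r$. Hence $A_O$ has rank $r$, and its torsion submodule $T$ is
a nonzero direct summand. Multiplication by $h$ factors through a free
module, so it kills $T$. Any $v \in T \smallsetminus tT$ has the required
properties.
\end{proof}

\begin{prop}
\label{p:nonCM}
If $X$ is not Cohen--Macaulay, then $\dim S_m > n(m+1)$ for all $m \gg 0$.
\end{prop}

\begin{proof}
Choose $b \in B$ where the fiber of $A$ has dimension greater than $r$, and
let $\mu$ be the multiplicity of $h$ at $b$. The arcs $(\gamma,\zeta)$ on $M$
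with
\[
\gamma(0) = b, \qquad \ord_\gamma(h) = \mu, \qquad \ord(\zeta) \ge \mu
\]
form a cylinder of codimension $n + \mu$. By Lemma~\ref{l:torsion}, all their
truncations are spectral jets. Thus $\dim S_m \ge (n+1)(m+1) - n - \mu$ for
$m \ge \mu$.
\end{proof}

\section{Discrepancies}
\label{s:discr}

Throughout this section $X$ is Cohen--Macaulay. We prove Theorem~C, allowing
an auxiliary ideal in its first half.

\subsection{Notation on a resolution}
\label{ss:res}

Let $\fra \subset \cO_M$ be an ideal, possibly trivial, that vanishes on no
component of $V$. Let $\Sigma$ be the union of $\Sing V$ and the zero set of
$\fra$. Choose a log resolution $g\colon N \to M$ of
$\chi\cdot\frc\cdot\fra\cdot\cI_\Sigma$ that is an isomorphism away from
$\Sigma$, and on which the proper transform $Y$ of $V$ is smooth. Let
$F_1,\dots,F_s$ be the components of $g^{-1}(\Sigma)$, and put $F_0 = Y$.
Then $D = \sum_{j \ge 0} F_j$ has simple normal crossings.

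Since $Y$ is normal, $g$ induces a resolution $f\colon Y \to X$. Write
$\fra\cdot\cO_N = \cO_N(-G)$ with $G = \sum b_jF_j$, and
$K_{N/M} = \sum k_jF_j$. Set
\[
e_j := \ord_{F_j}(\chi) - \ord_{F_j}(\frc), \qquad a_j := k_j + 1 - e_j.
\]
We have $e_0 = 1$ and $a_0 = b_0 = 0$. Moreover $e_j \ge 0$ for all $j$, and
$e_j \ge 1$ if $g(F_j) \subset V$, by Lemma~\ref{l:smith}.

\begin{lem}
\label{l:order}
Let $j \ge 1$ and let $E$ be a component of $F_j \cap Y$. Then
\[
a_j = 1 + \min\{\ord_E(f^*\eta) \mid \eta \in H^0(X,\om_X)\}.
\]
\end{lem}

\begin{proof}
By Lemma~\ref{l:cond}, the sections of $\om_X$ are the residues of the
sections of $\frc\cdot\om_M(V)$. The pull-backs of the latter generate the
line bundle $\om_N\big(Y - \sum_{j \ge 1}(a_j-1)F_j\big)$. Take residues
along $Y$.
\end{proof}

\begin{rmk}
For a normal variety, the right-hand side is the log Jacobian discrepancy of
$E$ over the pair $(X,\frd_X^{-1})$, as follows from \cite[\S2.3]{dFD14}. It
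is the usual log discrepancy when $X$ is Gorenstein. We will not use this.
\end{rmk}

\subsection{Inversion of adjunction}

For $\lambda \ge 0$, consider the Grauert--Riemenschneider sheaf of the pair,
\[
\om^{\rm GR}_{(X,\fra^\lambda)} := f_*\om_Y\big(-\rd{\lambda G}|_Y\big)
\subset \om_X.
\]
Lemma~\ref{l:order} concerns only the divisors that meet $Y$. Jets of $M$ see
all of the $F_j$, so we need to control the others as well.

\begin{thm}
\label{t:inv-rat}
The following are equivalent.
\begin{enumerate}
\item[(i)] $\om^{\rm GR}_{(X,\fra^\lambda)} = \om_X$.
\item[(ii)] $a_j > \lambda b_j$ for every $j \ge 1$ such that $F_j$ meets $Y$.
\item[(iii)] $a_j > \lambda b_j$ for every $j \ge 1$ such that $g(F_j)$ meets $V$.
\end{enumerate}
\end{thm}

\begin{proof}
Since $a_j$ is an integer, $a_j > \lambda b_j$ is equivalent to
$a_j - 1 \ge \rd{\lambda b_j}$. So (i) and (ii) are equivalent by
Lemma~\ref{l:order}, and (iii) clearly implies (ii).

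Assume (i). Define an ideal $\cJ \subset \cO_M$ by
$g_*\om_N(Y - \rd{\lambda G}) = \cJ\cdot\om_M(V)$, and consider
\[
0 \to \om_N(-\rd{\lambda G}) \to \om_N(Y - \rd{\lambda G})
\to \om_Y(-\rd{\lambda G}|_Y) \to 0.
\]
The first sheaf has no higher direct images under $g$, by local vanishing for
multiplier ideals \cite[\S9.4.A]{Laz04}. Hence
\[
\cJ\cdot\om_V = \pi_*\om^{\rm GR}_{(X,\fra^\lambda)}
= \pi_*\om_X = \frc\cdot\om_V,
\]
that is, $\cJ + (\chi) = \frc$. By Lemma~\ref{l:cond}(b) and Nakayama's
lemma, $\cJ = \frc$ in a neighborhood of $V$. On that neighborhood, the
sections of $\frc\cdot\om_M(V)$ therefore vanish to order at least
$\rd{\lambda b_j}$ along $F_j$ for $j \ge 1$. Their minimal order is $a_j-1$,
and (iii) follows.
\end{proof}

For Du Bois singularities we use three results. Write
$\DD = R\cH om(-,\om^\bullet)$ for Grothendieck duality.
\begin{enumerate}
\item
If $g\colon N \to M$ is a log resolution of a reduced subscheme $V$ of a
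smooth variety, is an isomorphism away from $V$, and
$D = g^{-1}(V)_{\rm red}$, then $\DB_V \simeq Rg_*\cO_D$, compatibly with the
maps from $\cO_V$ \cite[Theorem~4.6]{Sch07}.
\item
For every reduced scheme $T$, the map $\DD\DB_T \to \DD\cO_T$ is injective on
all cohomology sheaves \cite[Theorem~3.3]{KS16}.
\item
If a resolution $f\colon Y \to X$ is an isomorphism away from a reduced closed
subscheme $T$, and $E = f^{-1}(T)_{\rm red}$ is a simple normal crossing
divisor, then $\cI_T \to \cO_X \to \cO_T$ maps naturally to an exact triangle
$Rf_*\cO_Y(-E) \to \DB_X \to \DB_T$. This follows from
\cite[Proposition~4.11]{DB81}.
\end{enumerate}

\begin{thm}
\label{t:inv-DB}
Take $\fra = \cO_M$. The following are equivalent.
\begin{enumerate}
\item[(i)] $X$ has Du Bois singularities.
\item[(ii)] $a_j \ge 0$ for every $j \ge 1$ such that $F_j$ meets $Y$.
\item[(iii)] $a_j \ge 0$ for every $j \ge 1$.
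\end{enumerate}
\end{thm}

\begin{proof}
Here $\Sigma = \Sing V$, so $D = g^{-1}(V)_{\rm red}$. Assume (i). By
functoriality and~(1), the map $\cO_V \to \pi_*\cO_X \simeq \pi_*\DB_X$
factors through $Rg_*\cO_D$. Dually, the trace factors as
\[
\pi_*\om_X \to g_*\om_D \to \om_V.
\]
Push forward the sequence $0 \to \om_N \to \om_N(D) \to \om_D \to 0$. Since
$g_*\om_N = \om_M$ and $R^1g_*\om_N = 0$, the image of $g_*\om_D$ in
$\om_V = \om_M(V)/\om_M$ is $g_*\om_N(D)/\om_M$. Lemma~\ref{l:cond} now gives
$\frc\cdot\om_M(V) \subset g_*\om_N(D)$, which is (iii). Clearly (iii)
implies~(ii).

Assume (ii). Put $T = \pi^{-1}(\Sigma)_{\rm red}$ and
$E = \sum_{j \ge 1} F_j|_Y$. We have $\om_X^\bullet = \om_X[n]$, so the dual
of~(3) gives a commutative diagram with exact rows
\[
\xymatrix{
\cH^{-n}\DD\DB_X \ar[r]\ar[d] & f_*\om_Y(E) \ar[r]\ar[d]
& \cH^{1-n}\DD\DB_T \ar[d] \\
\om_X \ar[r] & \cH om(\cI_T,\om_X) \ar[r] & \cH^{1-n}\DD\cO_T.
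}
\]
The sheaf $\cH om(\cI_T,\om_X)$ is torsion-free and contains $\om_X$.

Let $\eta$ be a local section of $\om_X$. By Lemma~\ref{l:order},
$\eta' = f^*\eta$ is a section of $f_*\om_Y(E)$. The images of $\eta$ and
$\eta'$ in $\cH om(\cI_T,\om_X)$ agree away from $T$, hence everywhere. So
$\eta'$ maps to zero in the lower right corner. The right vertical arrow is
injective by~(2), and thus $\eta'$ lifts locally to $\cH^{-n}\DD\DB_X$. The
lift maps to $\eta$.

This shows that $\DD\DB_X \to \om_X[n]$ is surjective on cohomology. It is
injective on cohomology by~(2), so it is a quasi-isomorphism. Dualizing once
more gives~(i).
\end{proof}

\begin{proof}[Proof of Theorem~C]
Take $\fra = \cO_M$. The divisors $F_1,\dots,F_s$ are then the exceptional
divisors of $g$, and they map into $V$. The number $a_F$ is the log
discrepancy of $F$ over $\big(N,\,Y + \sum_{j \ge 1}(1-a_j)F_j\big)$. Since
$Y$ is smooth and $D$ has simple normal crossings, both conditions can be
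checked on $F_1,\dots,F_s$. Apply Kempf's criterion and
Theorems~\ref{t:inv-rat} and~\ref{t:inv-DB}.
\end{proof}

\section{Rational and Du Bois singularities}
\label{s:rat-DB}

We now translate these inequalities into statements about dimensions.

\subsection{Contact loci}

Assume that $X$ is Cohen--Macaulay and keep the notation of
Section~\ref{ss:res}. Consider vectors $\nu = (\nu_0,\dots,\nu_s)$ of
nonnegative integers such that the $F_j$ with $\nu_j > 0$ have a common point.
Write
\[
e(\nu) = \sum e_j\nu_j, \qquad a(\nu) = \sum a_j\nu_j, \qquad
b(\nu) = \sum b_j\nu_j.
\]
Let $W_\nu \subset M_\infty$ be the image of the set of arcs on $N$ with order
of contact $\nu_j$ along each $F_j$. By \cite[Theorem~2.1]{ELM04}, $W_\nu$ is
a cylinder and
\begin{equation}
\label{eq:codim}
\codim W_\nu = \sum (k_j+1)\nu_j = e(\nu) + a(\nu).
\end{equation}
Every arc $\alpha$ not contained in $V \cup \Sigma$ lies in exactly one
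$W_\nu$. It then satisfies $e(\alpha) = e(\nu)$ and
$\ord_\alpha(\fra) = b(\nu)$. It is centered in $\Sigma$ if and only if
$\nu_j > 0$ for some $j \ge 1$.

\begin{lem}
\label{l:min}
Let $C \subset M_\infty$ be a nonempty cylinder that contains every $W_\nu$
that it meets. Then $\codim C = \min\{e(\nu) + a(\nu) \mid W_\nu \subset C\}$.
\end{lem}

\begin{proof}
Remove from $M_\infty$ the finitely many $W_\nu$ with $\sum\nu_j < q$. The
remaining arcs have order at least $q$ along the nonzero ideal
$\chi\cdot\cI_\Sigma$. The codimension of this contact locus tends to infinity
with $q$, so the assertion follows from \eqref{eq:codim}.
\end{proof}

\subsection{The criterion}

\begin{proof}[Proof of Theorem~A]
If $X$ is not Cohen--Macaulay, then both sides of (a) and of (b) are false, by
Proposition~\ref{p:nonCM}. So assume that $X$ is Cohen--Macaulay, and take
$\fra = \cO_M$.

By Lemma~\ref{l:smith}, the part of $S_m$ over $V_{\rm reg}$ is
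$(V_{\rm reg})_m$. It has pure dimension $n(m+1)$, and its components
correspond to those of $X$. Let $S_m'$ be the part of $S_m$ over $\Sing V$.
We may assume that $\Sing V$ is not empty, since otherwise $X$ is smooth and
$S_m = X_m$. Lemmas~\ref{l:smith} and~\ref{l:min}, applied to
$\psi_m^{-1}(S_m')$, give
\begin{equation}
\label{eq:dim}
n(m+1) - \dim S'_m = \min_\nu \big\{\, e(\nu) - (m+1) + a(\nu) \,\big\}.
\end{equation}
The minimum is over all $\nu$ such that $e(\nu) \ge m+1$ and $\nu_j > 0$ for
some $j \ge 1$.

If $a_j \ge 1$ for all $j \ge 1$, then \eqref{eq:dim} is positive for every
$m$. If $a_j \ge 0$ for all $j \ge 1$, then it is nonnegative for every $m$.
Conversely, fix $j \ge 1$. Taking $m = e_j - 1$ and $\nu$ the $j$-th unit
vector shows that \eqref{eq:dim} is at most $a_j$ for this $m$.

The condition on $S_m$ in (a) is therefore equivalent to $a_j > 0$ for all
$j \ge 1$. The condition in (b) is equivalent to $a_j \ge 0$ for all
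$j \ge 1$. We conclude by Theorems~\ref{t:inv-rat} and~\ref{t:inv-DB}.
\end{proof}

\subsection{Rational thresholds}

Suppose that $X$ has rational singularities. Let $\fra \subset \cO_M$ vanish
at some point of $V$ but on no component of $V$. Following \cite{ST08}, its
\emph{rational threshold} is
\[
\rt(X,\fra) := \sup\big\{\lambda \ge 0 \mid
\om^{\rm GR}_{(X,\fra^\lambda)} = \om_X\big\}.
\]
For Gorenstein $X$ this is the log canonical threshold of $\fra\cdot\cO_X$.
For $1 \le \ell \le m+1$, let $S_m^\ell \subset S_m$ be the set of jets along
which $\fra$ vanishes to order at least $\ell$.

\begin{cor}
\label{c:rt}
We have
\[
\rt(X,\fra) = \min_{1 \le \ell \le m+1}
\frac{n(m+1) - \dim S_m^\ell}{\ell},
\]
where the minimum is over both $m$ and $\ell$.
\end{cor}

\begin{proof}
Put $\tau = \rt(X,\fra)$. By Lemma~\ref{l:min}, the numerator is the minimum
of $e(\nu) - (m+1) + a(\nu)$ over all $\nu$ with $e(\nu) \ge m+1$ and
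$b(\nu) \ge \ell$. For such $\nu$, the arcs in $W_\nu$ are centered in $V$, so
$g(F_j)$ meets $V$ whenever $\nu_j > 0$. Theorem~\ref{t:inv-rat}(iii) gives
$a(\nu) \ge \tau b(\nu) \ge \tau\ell$. So every quotient is at least $\tau$.

By Theorem~\ref{t:inv-rat}(ii), some $F_j$ meeting $Y$ has $b_j > 0$ and
$a_j = \tau b_j$. Take $\nu_0 = b_j$, $\nu_j = 1$, and the other entries zero.
Then the quotient for $m+1 = b_j + e_j$ and $\ell = b_j$ is at most $\tau$.
\end{proof}

\section{Counting eigenvalues}
\label{s:count}

The same resolution computes volumes over $\Z_p$ and over $\CC$. In this
section $\fra = \cO_M$.

\subsection{Eigenvalues modulo prime powers}
\label{ss:arith}

Let $X$ be as in Theorem~B. We assume that $\rho$, $z_0$, $h$ and the
factorization in Definition~\ref{d:adm} are defined over $\Q$, and we spread
them out over some $\Z[1/d]$. Two choices of model give the same numbers
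$E(p,m)$ for almost all $p$. Lemma~\ref{l:torsion} holds for the model, with
the same proof.

\begin{proof}[Proof of Theorem~B]
Clearly (b) implies (c) and (d). We show that (a) implies (b), and that (c)
and (d) both fail if (a) does.

Suppose first that $X$ is not Cohen--Macaulay. Choose $b$ and $\mu$ as in the
proof of Proposition~\ref{p:nonCM}, with $b$ defined over a number field. Let
$p$ be a large prime that splits completely in this field, so that
$b \in \Z_p^n$. The initial form of $h$ at $b$ is nonzero modulo $p$. Hence
the points $x \equiv b \pmod p$ with $\ord_p h(x) = \mu$ have volume at least
$p^{-n}(1 - \mu/p) \ge p^{-n}/2$. At each of them, Lemma~\ref{l:torsion} shows
that every multiple of $p^\mu$ is an eigenvalue modulo $p^m$. Thus
\[
E(p,m) \ge \tfrac12\, p^{m-\mu-n} \quad\text{for } m \ge \mu.
\]
There are infinitely many such primes, so (c) and (d) fail.

Now suppose that $X$ is Cohen--Macaulay. After enlarging $d$, the model of $A$
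is locally free. The proof of Lemma~\ref{l:smith} applies over $\Z_p$ and
gives
\[
E(p,m) = p^m \vol\{\alpha \in \Z_p^{n+1} \mid e(\alpha) \ge m\}.
\]
Choose the resolution of Section~\ref{ss:res} over $\Q$, with all $F_j$
smooth. It has good reduction at almost all primes. For
$J \subset \{0,\dots,s\}$, let $F_J^\circ$ be the set of points that lie on
$F_j$ exactly for $j \in J$.

On the residue disc of a point of $F_J^\circ(\FF_p)$, the equations of the
$F_j$ with $j \in J$ are part of a system of coordinates. The set where they
have orders $\nu_j$ has volume $p^{-n-1}(p-1)^{|J|}p^{-\sum\nu_j}$, and the
Jacobian of $g$ has order $\sum k_j\nu_j$ on it. As in
\cite[Theorem~3.1]{Den87}, the change of variables formula gives
\begin{equation}
\label{eq:denef}
E(p,m) = \sum_{J \ne \emptyset} w_J(p)
\sum_{\substack{\nu \in \Z_{>0}^J \\ e(\nu) \ge m}} p^{\,m - e(\nu) - a(\nu)},
\qquad
w_J(p) := \frac{\#F_J^\circ(\FF_p)\,(p-1)^{|J|}}{p^{n+1}}.
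\end{equation}
The weights $w_J(p)$ are bounded independently of $p$. The term $J = \{0\}$
equals $\#F_{\{0\}}^\circ(\FF_p)/p^n$. Since $Y$ is geometrically irreducible,
this is $1 + O(p^{-1/2})$ by the Lang--Weil estimate.

Assume (a), so that $a_j \ge 1$ for all $j \ge 1$ by Theorem~\ref{t:inv-rat}.
Let $J \ne \{0\}$. For fixed $(\nu_j)_{j \ge 1}$, the sum of $p^{m-e(\nu)}$
over the allowed values of $\nu_0$ is at most $2$. This also covers the case
$0 \notin J$, where $\nu_0 = 0$. The sum of $p^{-a(\nu)}$ over the remaining
indices is at most $1/(p-1)$. So the term of $J$ is $O(1/p)$, uniformly in
$m$. This proves~(b).

Assume that (a) fails. By Theorem~\ref{t:inv-rat}(ii), there is $j \ge 1$ such
that $F_j$ meets $Y$ and $a_j \le 0$. Choose a number field over which the
geometric components of $F_j$ and $F_j \cap Y$ are defined. For large primes
that split completely in it, Lang--Weil gives $w_{\{j\}}(p) \ge 1/2$ and
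$w_{\{0,j\}}(p) \ge 1/2$. All terms of \eqref{eq:denef} are nonnegative. For
$m = e_j$, the terms $J = \{0\}$ and $J = \{j\}$ add up to at least
$3/2 + O(p^{-1/2})$, so (c) fails. For $J = \{0,j\}$, there are
$\rd{(m-1)/e_j}$ vectors with $e(\nu) = m$, and each contributes at least
$1/2$. So (d) fails.
\end{proof}

\begin{rmk}
When the conditions of Theorem~B hold, dominated convergence in
\eqref{eq:denef} gives, for almost all $p$,
\[
\lim_{m \to \infty} E(p,m) = p^{-n}\sum_{J \ni 0} \#F_J^\circ(\FF_p)
\prod_{j \in J \smallsetminus \{0\}} \frac{p-1}{p^{a_j}-1}.
\]
For Gorenstein $X$, Lemma~\ref{l:order} identifies the right-hand side with
the normalized stringy point count of $X$. That invariant is thus the limit of
the average number of eigenvalues of one matrix of polynomials.
\end{rmk}

\subsection{Pseudospectra}

Let $X$ be Cohen--Macaulay over $\CC$ and let $B = \A^n$. The module $A$ is
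free by the Quillen--Suslin theorem, so $z$ acts by a matrix $Z(x)$ of
polynomials. Let $\sigma(x,y)$ be the smallest singular value of $y - Z(x)$.
The set $\{y \mid \sigma(x,y) < \epsilon\}$ is the
\emph{$\epsilon$-pseudospectrum} of $Z(x)$, see \cite{TE05}. For a compact set
$K \subset \CC^n$, let $v_K(\epsilon)$ be the integral of its area over
$x \in K$.

\begin{thm}
\label{t:pseudo}
The scheme $X$ has rational singularities if and only if
$v_K(\epsilon) = O(\epsilon^2)$ as $\epsilon \to 0$, for every $K$. It has Du
Bois singularities if and only if
$v_K(\epsilon) = O(\epsilon^2|\log\epsilon|^n)$ for every $K$.
\end{thm}

\begin{proof}
Away from $V$ we have $\sigma = |\chi|/\|\adj\Phi\|$. The set where $x \in K$
and $\sigma \le 1$ is compact. Cover its inverse image in $N$ by finitely many
polydiscs on which $D$ is a union of coordinate hyperplanes $u_j = 0$, for
$j \in J$. Up to factors bounded above and below, $\sigma\circ g$ equals
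$\prod|u_j|^{e_j}$ and the real Jacobian of $g$ equals $\prod|u_j|^{2k_j}$.

Put $\xi_j = -\log|u_j|$ and $L = -\log\epsilon$. Up to constants and a
bounded shift of $L$, the contribution of a polydisc is
\[
I_J(L) = \int_{\xi \in \R_{\ge 0}^J,\; e(\xi) \ge L}
\exp\big(-2e(\xi) - 2a(\xi)\big)\,d\xi.
\]
Recall that all $e_j \ge 1$ and that $|J| \le n+1$. If all $a_j \ge 0$, then
$I_J(L) = O(L^n\epsilon^2)$. If $a_j \ge 1$ for all $j \ge 1$, then
$I_J(L) = O(\epsilon^2)$, as one sees by integrating first in $\xi_0$ when
$0 \in J$.

For the converses, take $K$ large. If $X$ does not have rational
singularities, some $F_j$ with $j \ge 1$ meets $Y$ and has $a_j \le 0$. Then
$I_{\{0,j\}}(L)$ is at least a positive constant times $L\epsilon^2$. If $X$
is not Du Bois, some $a_j$ is negative. Then $I_{\{j\}}(L)$ is a positive
constant times $\epsilon^{2 + 2a_j/e_j}$.
\end{proof}

\section{Examples}

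The first example compares spectral jets with ordinary ones. The second shows
where the analogy with local complete intersections stops.

\begin{eg}
Let $A$ be standard graded and Cohen--Macaulay, and let $\rho$ and $z$ be given
by general linear forms. Let $q$ be the largest degree in a homogeneous basis
of $A$ over $P$. The module $\om_X$ begins in degree $n-q$, and $\om_V$ is
generated in degree $n+1-r$. By Lemma~\ref{l:cond}, $\frc$ has order $r-1-q$
at the origin. So the blow-up of the origin of $M$ has $e = q+1$ and
$a = n-q$.

It follows that a general $q$-jet of $M$ centered at the origin is spectral.
These jets form a set of dimension $(n+1)q$. Theorem~A thus recovers the
familiar necessary conditions $q < n$ for rational singularities and $q \le n$
for Du Bois singularities.

For the cone over the rational normal curve of degree $r \ge 4$, we have $n=2$
and $q = 1$. The fiber of $S_1$ over the origin has dimension $3$, below the
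critical value $4$. The fiber of $X_1$ over the vertex has dimension
$r+1 > 4$. The jet schemes of $V$ are also too large, since $V$ has
multiplicity $r > 3$ at the origin of $\A^3$.
\end{eg}

\begin{eg}
\label{eg:mld}
On a normal log canonical local complete intersection, the minimal log
discrepancy at a point is the minimum over $m$ of $n(m+1)$ minus the dimension
of the fiber of $X_m$ over that point \cite{EM04}. The analogous statement for
$S_m$ is false, even when $X$ is smooth.

Let $X = \A^2$ with coordinates $u,v$, and take $\rho = (u^2,v^2)$ and
$z = uv + u^5$. The four conjugates of $z$ are distinct, so $z$ is primitive.
For a $1$-jet $(\gamma,\zeta) = (c_1t,c_2t,c_3t)$ centered at the origin,
\[
A_\gamma = \CC[t,u,v]/(t^2,\; u^2 - c_1t,\; v^2 - c_2t).
\]
In this ring $z = uv$, and $(z - \zeta)(uv + c_3t) = 0$. The element
$uv + c_3t$ is not divisible by $t$. Hence the fiber of $S_1$ over the origin
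has dimension $3$, and the formula would give at most $4 - 3 = 1$. The minimal
log discrepancy is $2$.
\end{eg}

\end{document}
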